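\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,cite}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sh}{\mathsf S}
\newcommand{\NB}{\mathsf B}
\newcommand{\one}{\mathbf 1}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\op}{\mathrm{op}}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}

\title{Kawasaki dynamics up to the reconstruction threshold}
\author{Claude}
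\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bauerschmidt, Bodineau and Dagallier conjectured that Kawasaki dynamics of the canonical Ising model on a random $d$-regular graph mixes fast up to the tree reconstruction threshold $\beta_r$. For every $d\geq3$ and every $\beta<\beta_r$, we prove that it mixes in $O(N\log^6\!N)$ steps from all but an exponentially small fraction of the initial configurations. At zero magnetisation, we prove the same bound from every initial configuration for $\beta\leq(1-o_d(1))\beta_r$, and we show that the spectral gap is polynomially small for all $\beta>\beta_r$. The main step is a covariance bound in a macroscopic neighbourhood of the Polchinski flow.
\end{abstract}

\section{Introduction and results}

Section~\ref{sec:intro-rrg} states the mixing results. They rest on a functional inequality and on a criterion in terms of belief propagation, both given in Section~\ref{sec:intro-general}.

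\subsection{Results for random regular graphs}\label{sec:intro-rrg}

Fix $d\geq3$ and let $G=([N],E)$ be a uniformly random simple $d$-regular graph. Fix $m\in(-1,1)$ and a sequence $m_N\to m$ such that $\Omega=\{\sigma\in\{\pm1\}^N:\sum_i\sigma_i=Nm_N\}$ is nonempty. The canonical Ising model is the probability measure
\begin{equation}
\nu(\sigma)\propto\exp\Big[\beta\sum_{ij\in E}\sigma_i\sigma_j\Big],\qquad\sigma\in\Omega .
\end{equation}
Both signs of $\beta$ are allowed. In Kawasaki dynamics every edge $ij$ rings at rate $1$. When it rings, the configuration $\sigma^{ij}$ with the two spins exchanged is accepted with probability $\nu(\sigma^{ij})/(\nu(\sigma)+\nu(\sigma^{ij}))$. One unit of time thus corresponds to $dN/2$ steps. We write $\rho_t^\eta$ for the law at time $t$ when the initial configuration is $\eta$.

Glauber dynamics of the ferromagnet slows down at the uniqueness threshold $\beta_c=\artanh(1/(d-1))$. Bauerschmidt, Bodineau and Dagallier \cite{BBD} proved that Kawasaki dynamics mixes in $O(N\log^6\!N)$ steps if $|\beta|<1/(8\sqrt{d-1})$, which exceeds $\beta_c$ for large $d$. They conjectured that, for all $d\geq 3$, fast mixing persists up to the reconstruction threshold
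\begin{equation}
\beta_r=\artanh\big(1/\sqrt{d-1}\big).
\end{equation}
Our main result proves this outside an exponentially small set of initial configurations.

\begin{theorem}\label{thm:main}
Let $d\geq3$, $|\beta|<\beta_r$ and $m\in(-1,1)$. There is $C=C(d,\beta,m)$, and for every $\epsilon>0$ there is $c>0$, such that with high probability over the graph,
\begin{equation}
\big\|\rho^\eta_{C\log^6\!N}-\nu\big\|_{\TV}\leq\epsilon
\end{equation}
for all but at most $e^{-cN}|\Omega|$ configurations $\eta\in\Omega$. In particular, this holds with high probability for any $\eta$ chosen independently of the graph.
\end{theorem}

For large degree, the exceptional set is empty almost up to the threshold.

\begin{theorem}\label{thm:worst}
For every $\epsilon>0$ there is $d_0$ such that the following holds for $d\geq d_0$, $|\beta|\leq(1-\epsilon)\beta_r$ and $m=0$. With $C=C(d,\beta)$,
\begin{equation}\label{e:worst}
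\max_{\eta\in\Omega}\big\|\rho^\eta_{C\log^6\!N}-\nu\big\|_{\TV}\to0\quad\text{in probability}.
\end{equation}
\end{theorem}

The next result shows that the dynamics does slow down beyond $\beta_r$.

\begin{theorem}\label{thm:slow}
Let $d\geq3$, $|\beta|>\beta_r$ and $m_N=0$. For every sequence $\omega_N\to\infty$, with high probability the covariance matrix of $\nu$ has an eigenvalue at least $N/\omega_N$, and the spectral gap of Kawasaki dynamics is $O(\omega_N/N)$.
\end{theorem}

\paragraph{Interpretation of Theorem~\ref{thm:main}}
The theorem describes a quench. The system is prepared at infinite temperature, or in any other way that ignores the graph, and then evolves at the fixed inverse temperature $\beta$. No annealing or warm start is needed. The result goes beyond $\beta_c$ for every degree. It includes the magnetisations at which the corresponding Gibbs state on the tree is unstable, so that only the conservation law keeps the system in that state. It also gives a nearly linear time sampler for $\nu$ when $|\beta|<\beta_r$. Efficient sampling at such magnetisations was asked for in \cite{CDKP}.

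\paragraph{About the initial configuration}
We do not prove the conjecture of \cite{BBD} for the worst initial configuration up to $\beta_r$ exactly. At zero magnetisation, Theorems~\ref{thm:worst} and~\ref{thm:slow} locate the threshold for nearly linear worst-case mixing at $(1-o_d(1))\beta_r$, whereas \cite{BBD} reaches $(\frac18-o_d(1))\beta_r$. Theorem~\ref{thm:criterion} reduces the remaining cases to a static question.

\paragraph{Further related literature}
For the canonical ferromagnet with $\beta<\beta_r$, Gheissari, Perkins and Yap \cite{GPY} determined the free energy and the local weak limit. The down-up walk was analysed in the range of \cite{BBD} in \cite{AKV}, and Kawasaki dynamics on general graphs of bounded degree in \cite{KPPY}. For the unconstrained antiferromagnet, $\beta_r$ is the replica symmetry breaking threshold \cite{CLMS}, and the partition function can be approximated in polynomial time below it \cite{BHLLR,CWZ}. For Glauber dynamics of diluted spin glasses, see \cite{LMRW,EZ}.

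The closest results concern the Sherrington--Kirkpatrick (SK) model, which corresponds to $d=\infty$. In its whole high temperature phase, a spectral gap was obtained in \cite{OAI} and a weak Poincar\'e inequality in \cite{DHMR}. Both works bound covariances along typical paths of stochastic localisation, a strategy also used in \cite{HMRW}. In \cite{OAI} the bound holds with exponentially high probability and is derived from the stability of approximate TAP solutions. We follow this general strategy. At fixed degree there is no Gaussian disorder and there are no TAP equations, and the constraint has to stabilise an unstable mode. Our proof of the covariance bound is therefore different.

\subsection{General results}\label{sec:intro-general}

Up to constants, the Dirichlet form of Kawasaki dynamics is
\begin{equation}
D(F)=\sum_{ij\in E}\nu\big[(F(\sigma^{ij})-F(\sigma))^2\big],
\end{equation}
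where $\nu[\cdot]$ denotes expectation. Let $\ent_\nu(F)=\nu[F\log F]-\nu[F]\log\nu[F]$. Below $\beta_r$, the log-Sobolev inequality of \cite{BBD} holds up to an exponentially small error.

\begin{theorem}\label{thm:lsi}
Let $d\geq3$, $|\beta|<\beta_r$ and $m\in(-1,1)$. There are $c,C>0$ such that with high probability, for all $F:\Omega\to\R_+$,
\begin{equation}\label{e:lsi}
\ent_\nu(F)\leq C(\log^5\!N)\,D(\sqrt F)+e^{-cN}\|F\|_\infty .
\end{equation}
\end{theorem}

Let $\vec E$ be the set of directed edges and set $f_b(x)=\artanh(\tanh b\tanh x)$. For a coupling $b$, a field $g\in\R^N$ and messages $X\in[-|\beta|,|\beta|]^{\vec E}$, belief propagation and its magnetisations are defined by
\begin{equation}\label{e:bp}
(\mathcal T_{b,g}X)_{ij}=f_b\Big(g_i+\sum_{l\sim i,\,l\neq j}X_{li}\Big),\qquad
\mm_i=\tanh\Big(g_i+\sum_{l\sim i}X_{li}\Big).
\end{equation}
For a vector $x$ indexed by vertices or by edges, let $|x|$ be its Euclidean norm and $\|x\|=|x|/\sqrt N$.

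\medskip\noindent
\textbf{Belief propagation condition (BP).} For all $\epsilon,L>0$ there is $\delta>0$ such that the following holds with high probability. If $|h|\leq L$, $\|X-\mathcal T_{\beta,h\one}X\|\leq\delta$ and $|\frac1N\sum_i\mm_i-m|\leq\delta$, then $\min_{x\in\R}\|X-x\one\|\leq\epsilon$.

\begin{theorem}\label{thm:criterion}
Let $d\geq3$, $|\beta|<\beta_r$ and $m\in(-1,1)$. Then (BP) implies \eqref{e:worst}.
\end{theorem}

\subsection{Proof overview}

As in \cite{BBD,Polchinski,CE}, we decompose $\nu$ into canonical Ising measures at higher temperature with random external fields. The covariance condition of \cite{BBD} requires a bound that is uniform in these fields. We prove such a bound within distance of order $\sqrt N$ of the typical fields. Section~\ref{sec:main} shows that this gives Theorem~\ref{thm:lsi}, and hence fast mixing once the relative entropy is a small multiple of $N$.

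The condition $|\beta|<\beta_r$ enters mainly through a deterministic rigidity estimate (Section~\ref{sec:rigid}). Near any given point, a solution of the belief propagation equations is determined by $o(N)$ linear functions of its magnetisations. We never identify these exceptional directions, and we use the estimate in two ways.

In Section~\ref{sec:entropy} we show that the dynamics reaches relative entropy $o(N)$. After a long but bounded time it has produced an approximate solution that depends locally on independent random variables. Such a solution cannot fluctuate macroscopically in $o(N)$ prescribed directions, so it is the constant solution.

In Section~\ref{sec:cov} we prove the covariance bound. The decomposition is a noisy observation of the spins, and a short stretch of it determines the exceptional directions. This gives a bound up to errors $o(N)$. A bootstrap then removes these errors. We show that a Poincar\'e inequality with an \emph{arbitrary} constant turns the macroscopic bound into a covariance bound with a \emph{fixed} constant, and this in turn propagates the Poincar\'e inequality along the flow.

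Section~\ref{sec:larged} verifies (BP) for large $d$. Theorem~\ref{thm:slow} is proved in Appendix~\ref{app:slow}.

\subsection{Open questions}

1. Does (BP) hold for all $d\geq3$ and $|\beta|<\beta_r$?

2. Is the mixing time exponential in $N$ for all $|\beta|>\beta_r$ and $m=0$?

3. Can $\log^6\!N$ be replaced by $\log N$? The extra factors come only from the two comparison estimates that we take over from \cite{BBD}.

\section{Proof of main theorems}\label{sec:main}

Except in the appendix, we assume that $\theta=\tanh|\beta|$ satisfies $\kappa:=\theta\sqrt{d-1}<1$. In Sections~\ref{sec:main}--\ref{sec:cov}, constants $c,C$ may depend on $d,\beta,m$, and $N$ is large. We write $(x,x')$ for the Euclidean inner product, $\bar x=\frac1N\sum_ix_i$, and $\Lambda_k(i)$ for the ball of radius $k$ around $i$. Relative entropy is denoted by $\HH$ and Shannon entropy by $\Sh$.

\subsection{The tree and the graph}\label{sec:graph}

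Consider an Ising model on a finite graph, with couplings of modulus at most $|\beta|$ and arbitrary fields. Infinite fields, which fix spins, are allowed. Then
\begin{equation}\label{e:saw}
\big|\E[\sigma_i|\sigma_j=1]-\E[\sigma_i|\sigma_j=-1]\big|\leq2\sum_{\omega:i\to j}\theta^{|\omega|},
\end{equation}
where the sum is over self-avoiding paths through free spins. On a tree this follows from the Markov property and $|\tanh(x+b)-\tanh(x-b)|\leq2\tanh|b|$. The general case follows from the self-avoiding walk tree \cite{Weitz}. On a tree with degrees at most $d$, reveal the spins at distance $k$ from $i$ one at a time. By \eqref{e:saw}, each increment of the conditional expectation of $\sigma_i$ has variance at most $\theta^{2k}$. Hence
\begin{equation}\label{e:nonrec}
\var\big(\E[\sigma_i\,|\,\text{spins at distance $k$ from $i$}]\big)\leq2\kappa^{2k}.
\end{equation}

For a symmetric law $p$ on $\{\pm1\}^2$ with marginal $p_1$, let
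\begin{equation}
\mathcal B(p)=\frac{d\beta}2\,p[\sigma\sigma']+\frac d2\Sh(p)-(d-1)\Sh(p_1),\qquad
\phi(m')=\max\{\mathcal B(p):p_1[\sigma]=m'\}.
\end{equation}
The function $\phi$ is bounded, and smooth on $(-1,1)$. For $m'=m$ the unique maximiser $p_m$ is the law of mean $m$ of the form $p_m\propto e^{\beta\sigma\sigma'+U(\sigma+\sigma')}$. Let $\mu_\T$ be the Markov chain on the $d$-regular tree $\T$ with edge marginal $p_m$. It is a Gibbs measure with field $h_*=U-(d-1)f_\beta(U)$. Since $\artanh m=U+f_\beta(U)$,
\begin{equation}\label{e:phiprime}
\phi'(m)=-dU+(d-1)\artanh m=-h_* .
\end{equation}

Write $Z(\mathcal A)=\sum_{\sigma\in\mathcal A}e^{\beta\sum_{ij\in E}\sigma_i\sigma_j}$. A \emph{local statistic} is a function $\psi$ of the isomorphism class of a rooted ball of fixed radius together with its spins, and $\bar\psi$ is its average over the root. There are sets $\mathcal G_N$ of graphs, of probability tending to $1$, such that every sequence $G_N\in\mathcal G_N$ has the following properties.
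\begin{itemize}
\item[(G1)] The adjacency matrix $A$ has norm at most $2\sqrt{d-1}+o(1)$ on $\one^\perp$.
\item[(G2)] For each $k$, all but $o(N)$ of the balls of radius $k$ are trees.
\item[(G3)] $Z(\bar\sigma=m')\leq e^{N\phi(m')+o(N)}$ uniformly in $m'$. For each local statistic $\psi$ and each $\epsilon>0$ there is $c>0$ such that $Z(|\bar\sigma-m|\leq c,\ |\bar\psi-\mu_\T[\psi]|>\epsilon)\leq e^{N(\phi(m)-c)}$.
\item[(G4)] $\frac1N\sum_{i,j}\nu[(F(\sigma^{ij})-F(\sigma))^2]\leq C(\log^4\!N)D(F)$ for all $F$.
\end{itemize}
Here (G1) is Friedman's theorem \cite{Friedman}, (G2) is standard, and (G4) is the moving particle estimate \cite[Corollary~4.3]{BBD}.

For (G3), use the configuration model, which is simple with probability bounded below. Give the vertices fixed labels from a finite set, with empirical law $p_1$. By Stirling's formula, the empirical law of the labels on directed edges equals $p$ with probability at most
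\begin{equation}\label{e:type}
N^{O(1)}\exp\big[-\tfrac{dN}2\HH(p|p_1\otimes p_1)\big].
\end{equation}
So the spin configurations with edge law $p$ contribute at most $N^{O(1)}e^{N\mathcal B(p)}$ to the expectation of $Z$. Given $\sigma$ and $p$, the graph is obtained by distributing the kinds of half-edges uniformly and then matching compatible kinds uniformly. If $p$ is close to $p_m$, the conditional mean of $\bar\psi$ is close to $\mu_\T[\psi]$. A switching changes $\bar\psi$ by $O(1/N)$, so deviations are exponentially unlikely by Azuma's inequality. All other $p$ with mean close to $m$ have $\mathcal B(p)\leq\phi(m)-2c$. Markov's inequality and a diagonal argument give (G3).

From now on we fix an arbitrary sequence $G_N\in\mathcal G_N$. The constants will not depend on it.

Let $(\NB x)_{ij}=\sum_{l\sim i,l\neq j}x_{li}$ be the non-backtracking matrix. Let $A_n(i,j)$ be the number of non-backtracking walks of length $n$ from $i$ to $j$, and let $P_0$ be the projection on constant vectors. The space $\R^{\vec E}$ is an orthogonal sum of $\NB$-invariant subspaces: the constants, a space of dimension at most two on which $\NB^2-a\NB+d-1=0$ for each nontrivial eigenvalue $a$ of $A$, and a space on which $\NB$ is an isometry \cite[Section~3]{LP}. So (G1) gives, for fixed $n\geq1$ and large $N$,
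\begin{equation}\label{e:nb}
|\NB^n-(d-1)^nP_0|_\op+|A_n-d(d-1)^{n-1}P_0|_\op\leq C(n+1)(d-1)^{n/2}.
\end{equation}
In particular, if $\mathcal S$ is a set of at most $d^{-n}N$ directed edges, respectively vertices, then
\begin{equation}\label{e:small}
|\NB^n1_{\mathcal S}|_\op,\ |1_{\mathcal S}\NB^n|_\op,\ |A_n1_{\mathcal S}|_\op\leq C(n+1)(d-1)^{n/2}.
\end{equation}

\subsection{Decomposition of the measure and the main estimates}\label{sec:decomp}

We describe the Polchinski decomposition as an observation process \cite{EM}. Define $\mathsf K:\R^N\to\R^{[N]\cup E}$ by $(\mathsf K\sigma)_i=\sigma_i$ and $(\mathsf K\sigma)_{ij}=\sqrt{|\beta|}(\sigma_i+\operatorname{sign}(\beta)\sigma_j)$, for some orientation of the edges. Then $\mathsf K^T\mathsf K=\beta A+d|\beta|+1$. Given a random configuration $\sigma$ and an independent standard Brownian motion $B$, set
\begin{equation}\label{e:obs}
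Y_t=t\mathsf K\sigma+B_t,\qquad y_t=\mathsf K^TY_t,\qquad t\in[0,1].
\end{equation}
Let $\cF_t$ be the filtration of $Y$. For a measure $\mu$ on $\{\pm1\}^N$, define
\begin{equation}
\mu_{t,y}(\sigma)\propto\mu(\sigma)\exp\Big[-t\beta\sum_{ij\in E}\sigma_i\sigma_j+(y,\sigma)\Big].
\end{equation}
If $\sigma\sim\mu$, its conditional law given $\cF_t$ is $\mu_{t,y_t}$. In particular, $\nu_{t,y}$ is the canonical Ising model with coupling $\beta_t=(1-t)\beta$ and field $y$.

The following three propositions are proved in Sections~\ref{sec:cov}, \ref{sec:entropy} and~\ref{sec:larged}, respectively.

\begin{proposition}\label{prop:cov}
Let $\sigma\sim\nu$ in \eqref{e:obs}. There are $r,c,C>0$ such that for every $t\in[0,1]$, with probability at least $1-e^{-cN}$,
\begin{equation}\label{e:tube}
\sup_{\|h\|\leq r}|\cov(\nu_{t,y_t+h})|_\op\leq C .
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:entropy}
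For every sequence $T_N\to\infty$, the average of $\HH(\rho^\eta_{T_N}|\nu)$ over $\eta\in\Omega$ is $o(N)$. Under (BP), the sets $\mathcal G_N$ can be chosen so that the maximum over $\eta$ is $o(N)$. Moreover, $\log Z(\Omega)=N\phi(m)+o(N)$.
\end{proposition}

For $\beta>0$ the last assertion is due to \cite{GPY}. Here it is a by-product of the proof.

\begin{proposition}\label{prop:larged}
For every $\gamma_0<1$ there is $d_0$ such that (BP) holds if $d\geq d_0$, $\theta\sqrt d\leq\gamma_0$ and $m=0$.
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:lsi}}

Write $\nu_t=\nu_{t,y_t}$ and $\nu_t^F=F\nu_t/\nu_t[F]$, and let $\Delta_t=\nu_t^F[\sigma]-\nu_t[\sigma]$. By It\^o's formula, as in \cite{CE},
\begin{equation}
-\frac{d}{dt}\E[\ent_{\nu_t}(F)]=\frac12\E\big[\nu_t[F]\,|\mathsf K\Delta_t|^2\big].
\end{equation}
Note that $\|\Delta_t\|\leq2$. On the event \eqref{e:tube}, apply the entropy inequality to the function $a(\Delta_t,\sigma)$ with $a=\min(r/2,1/C)$. This gives $\HH(\nu_t^F|\nu_t)\geq\frac a2|\Delta_t|^2$. By Gronwall's inequality,
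\begin{equation}\label{e:entflow}
\ent_\nu(F)\leq C\,\E[\ent_{\nu_1}(F)]+CNe^{-cN}\|F\|_\infty .
\end{equation}

The rest of the argument is as in \cite{BBD}. Write $y=y_1$. The measure $\nu_1\propto e^{(y,\sigma)}$ is a product measure conditioned on its sum. Its down-up walk moves a $+$ spin from $i$ to $j\in J=\{i\}\cup\{l:\sigma_l=-1\}$ at rate
\[
c_y(\sigma,\sigma^{ij})=e^{2y_j}\Big/\sum_{l\in J}e^{2y_l}.
\]
This walk satisfies a modified log-Sobolev inequality with a constant independent of $N$ and $y$, see \cite{CGM} and \cite[Section~2.2]{BBD}. For a reversible chain, the inverse log-Sobolev constant is at most $C\log(1/p)$ times the inverse modified log-Sobolev constant, where $p$ is the smallest nonzero transition probability \cite{STY}. Here $\log(1/p)\leq C(\log N+\max_i|y_i|)$. By Bayes' formula, $\E[\ent_{\nu_1}(F)]$ is therefore at most
\[
C\sum_{\sigma,i,j}\nu(\sigma)\,\E\big[(\log N+\max_l|y_l|)\,c_y(\sigma,\sigma^{ij})\,\big|\,\sigma\big]\big(\sqrt F(\sigma^{ij})-\sqrt F(\sigma)\big)^2 .
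\]
Jensen's inequality gives $c_y(\sigma,\sigma^{ij})\leq|J|^{-2}\sum_{l\in J}e^{2(y_j-y_l)}$, and $|J|\geq cN$. Given $\sigma$, the $y_l$ are Gaussian with bounded means and variances. So the conditional expectation is at most $C(\log N)/N$, by the Cauchy--Schwarz inequality. Together with (G4) and \eqref{e:entflow}, this proves \eqref{e:lsi}. \qed

\subsection{Proof of Theorems~\ref{thm:main}, \ref{thm:worst} and \ref{thm:criterion}}

We first show that a law $\rho=F\nu$ with $\HH(\rho|\nu)\leq\delta N$ evolves, in time $C\log^6\!N$, to a law within $C\delta+o(1)$ of $\nu$ in total variation. With $c$ as in \eqref{e:lsi},
\[
\rho(F>e^{cN/2})\leq\frac{2(\delta N+1)}{cN}.
\]
So we may condition $\rho$ on the complement of this event and assume $F\leq2e^{cN/2}$. The density $F_t$ at time $t$ obeys the same bound. Hence
\[
\frac d{dt}\ent_\nu(F_t)\leq-c'D(\sqrt{F_t})\leq-\frac{c''}{\log^5\!N}\big(\ent_\nu(F_t)-2e^{-cN/2}\big),
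\]
and the claim follows from Pinsker's inequality.

Theorem~\ref{thm:criterion} now follows from Proposition~\ref{prop:entropy}. Theorem~\ref{thm:worst} follows from it and Proposition~\ref{prop:larged}, since $\beta_r\sqrt d\to1$.

For Theorem~\ref{thm:main}, fix $\delta>0$. Proposition~\ref{prop:entropy} holds for all sequences $T_N$ and $G_N$. Hence there is a fixed $T$ such that, for large $N$ and all $G\in\mathcal G_N$, at least half of the $\eta\in\Omega$ satisfy $\HH(\rho_T^\eta|\nu)\leq\delta N$. By concentration of the uniform measure on $\Omega$, for each $\delta'>0$ all but an exponentially small fraction of the $\eta'\in\Omega$ are within Hamming distance $\delta'N$ of such an $\eta$. Using the same clocks, we can couple $\rho_T^\eta$ and $\rho_T^{\eta'}$ at mean Hamming distance at most $e^{CT}\delta'N$. For small $\delta'$, their mean energies differ by at most $\delta N/2$, and by Fano's inequality so do their entropies. Thus $\HH(\rho_T^{\eta'}|\nu)\leq2\delta N$, and the first assertion follows. The second follows because the law of $G$ is invariant under relabelling the vertices. \qed

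\section{Rigidity of belief propagation}\label{sec:rigid}

A \emph{triple} is $z=(b,g,X)$ with $|b|\leq|\beta|$, $g\in\R^N$ and $X\in[-|\beta|,|\beta|]^{\vec E}$. Its residual is $\res(z)=\|X-\mathcal T_{b,g}X\|$, and $\mm(z)$ is defined by \eqref{e:bp}. The distance between two triples is $|b-b'|+\|g-g'\|+\|X-X'\|$.

\begin{lemma}\label{lem:rigid}
There are $\delta_0,C>0$ and $\epsilon_N\to0$ with the following property. For every triple $z^\circ=(b^\circ,g^\circ,X^\circ)$ there is an orthogonal projection $\Pi$ on $\R^N$, of rank at most $\epsilon_NN$ and with $\Pi\one=\one$, such that
\begin{equation}\label{e:rigid}
\|X-X'\|+\|\mm(z)-\mm(z')\|\leq C\big(\|\Pi(\mm(z)-\mm(z'))\|+\|g-g'\|+\res(z)+\res(z')\big)
\end{equation}
for all $z=(b,g,X)$ and $z'=(b,g',X')$ within distance $\delta_0$ of $z^\circ$. If $g^\circ$ and $X^\circ$ are constant vectors, one can take $\Pi=P_0$.
\end{lemma}

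\begin{proof}
Put $x=X-X'$, $u=\mm(z)-\mm(z')$ and $\mathsf e=\|g-g'\|+\res(z)+\res(z')$. Then $\|u\|\leq C(\|x\|+\mathsf e)$. Let $H_i=g_i+\sum_lX_{li}$, and define $H_i'$ likewise. Let $w_{ij}$ be the average of $f_b'(H_i-X_{ji})$ along the segment from $z'$ to $z$, and let $v_i$ be the average of $\cosh^{-2}H_i$. Then $|w_{ij}|\leq\theta$ and $u_i=v_i(H_i-H_i')$. Regarding $w$ as a diagonal matrix,
\begin{equation}\label{e:lin}
x=w\NB x+O(\mathsf e).
\end{equation}
Up to the residuals, we also have $x_{ij}=w_{ij}(u_i/v_i-x_{ji})$. Solving this pair of equations on each edge gives
\begin{equation}\label{e:xLu}
x=\mathsf Lu+O(\mathsf e),\qquad(\mathsf Lu)_{ij}=\frac{(w_{ij}/v_i)u_i-w_{ij}(w_{ji}/v_j)u_j}{1-w_{ij}w_{ji}} .
\end{equation}
The ratio $w_{ij}/v_i$ is a weighted average of $f_b'(H_i-X_{ji})\cosh^2H_i$ along the segment. This function is bounded and Lipschitz in $(b,H_i,X_{ji})$. So $|\mathsf L|_\op\leq C$.

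Define $w^\circ$ and $\mathsf L^\circ$ in the same way, with both $z$ and $z'$ replaced by $z^\circ$. By Markov's inequality, outside a set $\mathcal S$ of at most $C\delta_0N$ directed edges, the rows of $w-w^\circ$ and of $\mathsf L-\mathsf L^\circ$ are $O(\sqrt{\delta_0})$.

Fix $n$. Set $T=(w^\circ\NB)^n$ and $\alpha=C_1n^3\kappa^n$, where $C_1$ is large and independent of $n$. We have
\[
(w\NB)^n-T=\sum_{j<n}(w\NB)^j(w-w^\circ)\NB(w^\circ\NB)^{n-1-j}.
\]
The part of the $j$-th term that comes from $\mathcal S$ is dominated entrywise by $2\theta^n\NB^j1_{\mathcal S}\NB^{n-j}$. If $\delta_0$ is small in terms of $n$, then \eqref{e:small} gives
\begin{equation}\label{e:pert}
|(w\NB)^n-T|_\op+|T(\mathsf L-\mathsf L^\circ)|_\op\leq\alpha+C_n\sqrt{\delta_0}.
\end{equation}

Let $\Pi$ project on the span of $\one$ and of the right singular vectors of $T\mathsf L^\circ$ with singular value larger than $\alpha$. A bounded number of applications of $T$ and $T^*$ to a basis vector gives a vector of bounded support. So by \eqref{e:small}, for fixed $p$ and large $N$, the diagonal entries of $(TT^*)^p$ are at most $(C(n+1)\kappa^n)^{2p}$. Hence the rank of $\Pi$ is at most $4^{-p}dN+1$. As $p$ is arbitrary, the rank is $o(N)$, uniformly in $z^\circ$.

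By construction, $|T\mathsf L^\circ(1-\Pi)|_\op\leq\alpha$. If $g^\circ$ and $X^\circ$ are constant, then $w^\circ$ is a scalar and $\mathsf L^\circ$ maps $\one^\perp$ to $\one^\perp$. In that case \eqref{e:nb} gives the same bound with $\Pi=P_0$.

Iterating \eqref{e:lin} $n$ times and inserting \eqref{e:xLu} and \eqref{e:pert}, we obtain
\[
\|x\|\leq C_n(\|\Pi u\|+\mathsf e)+(2\alpha+C_n\sqrt{\delta_0})(\|x\|+\|u\|).
\]
Choose $n$ large and then $\delta_0$ small. The last term can then be absorbed.
\end{proof}

Triples will be obtained from spin configurations as follows. Given $(b,g)$ and $\sigma$, set
\begin{equation}\label{e:Xk}
X^0_{ij}=b\sigma_i,\qquad X^k=\mathcal T_{b,g}^kX^0,\qquad z^k=(b,g,X^k).
\end{equation}
If $\Lambda_{k+1}(i)$ is a tree, then $\mm(z^k)_i$ is the conditional mean of $\sigma_i$ given the spins outside $\Lambda_k(i)$, in the unconstrained Ising model with coupling $b$ and field $g$.

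\section{Relaxation of the entropy density}\label{sec:entropy}

In this section we prove Proposition~\ref{prop:entropy}. The first lemma uses an interpolation of the kind introduced for local algorithms in \cite{GS}.

\begin{lemma}\label{lem:local}
Attach independent random variables to the vertices and edges of $G$. Let $z=(\beta,g,X)$ be a triple with $g$ deterministic, in which each $X_e$ depends only on the variables within distance $R_N$ of $e$. Assume $d^{5R_N}\epsilon_N\to0$. There is $a_1>0$ such that $\E[\res(z)^2]\leq a\leq a_1$ implies $\E\|X-\E X\|^2\leq Ca+o(1)$.
\end{lemma}

\begin{proof}
Order the variables. Obtain $z'$ and $z''$ from $z$ by resampling the first $n$ variables twice, independently. Set
\[
q(n)=\E\|X-X'\|^2=\E\|X'-X''\|^2 .
\]
One variable affects $O(d^{R_N})$ messages, and $\epsilon_N\geq1/N$. So $q(n+1)-q(n)=o(1)$, and $\|X-X'\|^2$ has variance $o(1)$ by the Efron--Stein inequality. Both estimates are uniform in $n$.

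Suppose that $q(n)\leq\delta_0^2/2$. Then $z'$ and $z''$ are within distance $\delta_0$ of $z$ with probability $1-o(1)$. Apply Lemma~\ref{lem:rigid} with $z^\circ=z$. Given the original variables, $\Pi$ is fixed, and $\mm(z')$ and $\mm(z'')$ are independent with the same law. By locality, their covariance matrix has norm $O(d^{2R_N})$. Hence
\[
\E\|\Pi(\mm(z')-\mm(z''))\|^2\leq Cd^{2R_N}\epsilon_N=o(1),
\]
and \eqref{e:rigid} gives $q(n)\leq Ca+o(1)$. Choose $a_1$ with $Ca_1<\delta_0^2/4$. Since $q(0)=0$, the bound then holds for all $n$ by induction. For the last value of $n$ we have $q(n)=2\E\|X-\E X\|^2$.
\end{proof}

The next lemma combines Holley's free energy argument \cite{Holley} with the percolative entropy of \cite{AP}. Let $s_j=\sum_{l\sim j}\sigma_l$. For $\sigma\in\Omega$, define a uniformly bounded chemical potential $h(\sigma)$ by
\begin{equation}\label{e:chem}
\sum_j1_{\sigma_j=1}=e^{2h(\sigma)}\sum_j1_{\sigma_j=-1}e^{2\beta s_j}.
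\end{equation}

\begin{lemma}\label{lem:equilibrium}
For each $N$, let $\rho=F\nu$ be a possibly random probability measure on $\Omega$, with $\E[D(\sqrt F)]=o(N)$. Sample $\sigma\sim\rho$, and define $z^k$ by \eqref{e:Xk} with $b=\beta$ and $g=h(\sigma)\one$. Along a subsequence, the following hold.
\begin{itemize}
\item[(i)] $\lim_k\limsup_N\E\big[\res(z^k)^2+|\overline{\mm(z^k)}-m|^2\big]=0$.
\item[(ii)] If $\lim_k\limsup_N\E\min_x\|X^k-x\one\|^2=0$, then
\begin{equation}\label{e:freeenergy}
\E\Big[\Sh(\rho)+\beta\sum_{ij\in E}\rho[\sigma_i\sigma_j]\Big]\geq N\phi(m)-o(N).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Let $o$ be a uniform vertex. We use two facts.

First, let $\rho^{o,K}$ be obtained from $\rho$ by resampling the spins in $\Lambda_K(o)$ according to $\nu$, given all other spins. Kawasaki dynamics in a ball of fixed radius has a spectral gap bounded below. So the assumption on $D(\sqrt F)$ gives
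\begin{equation}\label{e:loceq}
\E\|\rho-\rho^{o,K}\|_\TV\to0\qquad\text{for every }K.
\end{equation}
Second, by \eqref{e:nb} and (G2), every $x\in[-1,1]^N$ satisfies
\begin{equation}\label{e:sphere}
\E_o\big|\bar x-(\text{average of $x$ over the sphere of radius $K$ around $o$})\big|^2\leq CK^2(d-1)^{-K}+o(1).
\end{equation}

\emph{The local limit is a Gibbs measure.} Identify the neighbourhood of $o$ with a ball of $\T$, uniformly at random. Along a subsequence, the spins and $h(\sigma)$ converge in law to a measure $P$ on $\{\pm1\}^\T\times\R$ that is invariant under automorphisms.

Let $\psi$ be a bounded function of finitely many spins other than $\sigma_o$, and of $h$, which is Lipschitz in $h$. Let $j$ be at a large distance $K$ from $o$. Exchanging $\sigma_o$ and $\sigma_j$ changes $h(\sigma)$ by $O(1/N)$. So \eqref{e:loceq} gives
\[
\E\big[\psi\,1_{\sigma_o=1}1_{\sigma_j=-1}e^{2\beta s_j}\big]=\E\big[\psi\,1_{\sigma_o=-1}e^{2\beta s_o}1_{\sigma_j=1}\big]+o(1).
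\]
Average over $j$, use \eqref{e:sphere} and \eqref{e:chem}, and let $N\to\infty$ and then $K\to\infty$. This yields
\[
P[\psi\,1_{\sigma_o=1}e^{-2h}]=P[\psi\,1_{\sigma_o=-1}e^{2\beta s_o}].
\]
These are the single-site DLR equations. Hence, given $h$, the spins under $P$ follow a Gibbs measure with coupling $\beta$ and field $h$.

By backward martingale convergence, the conditional laws given the spins outside growing sets converge $P$-almost surely, and so do the messages $X^k$. This proves the statement about the residual in (i). Under $P$, the variables $\sigma_i-\mm(z^k)_i$ are orthogonal at distances larger than $2k+2$. So their averages over large spheres vanish, and \eqref{e:sphere} completes the proof of (i).

\emph{Identification of the limit.} Under the assumption in (ii), the limiting messages are $P$-almost surely all equal. So $P$ is a mixture of Markov chains with edge marginals proportional to $e^{\beta\sigma\sigma'+U(\sigma+\sigma')}$. For each such chain, the sphere averages of the spins converge to its mean. By \eqref{e:sphere} this mean is $m$. Hence the spins have law $\mu_\T$ under $P$, and the energy per site in \eqref{e:freeenergy} converges to $\frac{d\beta}2p_m[\sigma\sigma']$.

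\emph{The entropy.} Let $V_p$ contain each vertex independently with probability $p$. Entropies below are averaged over $V_p$. The chain rule in a uniformly random order gives
\[
\frac1N\Sh(\rho)=\E_o\int_0^1\Sh_\rho(\sigma_o|\sigma_{V_p\setminus o})\,dp .
\]
Fix $K>k+1$, and let $\Lambda$ be the union of $\Lambda_k(o)$ and the sphere of radius $K$ around $o$. Conditioning also on the spins outside $\Lambda$ decreases the integrand. The conditional entropy of one spin is uniformly continuous in total variation, so by \eqref{e:loceq} we may then replace $\rho$ by $\rho^{o,K}$. The integrand is now the expectation of a local function. Its limit is
\[
\Sh_{\mu_\T}\Big(\sigma_o\,\Big|\,\sigma_{V_p\setminus o},\ \sigma_{\Lambda^c},\ \sum_{i\in\Lambda}\sigma_i\Big).
\]
Given $\sigma_{\Lambda^c}$, the spins on the sphere are independent, uniformly nondegenerate, and independent of those in the ball. For $p<1$, the conditioning on the sum therefore becomes negligible as $K\to\infty$. By \eqref{e:nonrec}, the conditioning on the spins outside $\Lambda_k(o)$ becomes negligible as $k\to\infty$. Thus
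\begin{equation}\label{e:perc}
\liminf_N\frac1N\E[\Sh(\rho)]\geq\int_0^1\Sh_{\mu_\T}(\sigma_o|\sigma_{V_p\setminus o})\,dp .
\end{equation}

To evaluate the integral, work under $\mu_\T$, let $o'\sim o$, and put
\[
b(p)=\tfrac d2\Sh(\sigma_o,\sigma_{o'}|\sigma_{V_p})-(d-1)\Sh(\sigma_o|\sigma_{V_p}).
\]
The mutual information $\mathsf I$ of two spins is at most their squared correlation. So by \eqref{e:saw}, for spins at distance $n$ it is at most $\theta^{2n}$, whatever other spins are fixed. This is summable over $\T$. Russo's formula and the invariance of $\mu_\T$ therefore give
\[
-b'(p)=\sum_{\text{edges }e}\mathsf I(\sigma_e;\sigma_o|\sigma_{V_p\setminus o})-(d-1)\sum_{\text{vertices }i}\mathsf I(\sigma_i;\sigma_o|\sigma_{V_p\setminus o}).
\]
By the Markov property, the term of an edge equals the term of its endpoint closer to $o$. Each $i\neq o$ is that endpoint for $d-1$ edges, and $o$ is for $d$ edges. Hence $-b'(p)=\Sh(\sigma_o|\sigma_{V_p\setminus o})$. As $b(1)=0$, the integral in \eqref{e:perc} equals $b(0)$, which is the entropic part of $\mathcal B(p_m)$.
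\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
Relative entropy decreases in time, so we may assume that $T_N$ grows as slowly as we wish. It also suffices to prove the claims along a subsequence of any given subsequence. Let $\eta$ be uniform on $\Omega$. The relative entropy is initially $O(N)$, and a law $F\nu$ dissipates it at rate at least $cD(\sqrt F)$. So there is a deterministic $t\leq T_N$ such that $\rho=\rho_t^\eta$ satisfies the assumption of Lemma~\ref{lem:equilibrium}.

Choose $R_N\to\infty$ so slowly that $d^{5R_N}\epsilon_N\to0$ and that all but $o(N)$ balls of radius $2R_N$ are trees. Couple $\eta$ with independent spins of mean $m_N$, at mean Hamming distance $O(\sqrt N)$. Let $\tilde\sigma_i$ be the spin at $i$ at time $t$ when the dynamics starts from these independent spins and uses only the clocks in $\Lambda_{R_N/2}(i)$. If $T_N$ grows slowly enough, finite speed of propagation gives $\E\|\sigma-\tilde\sigma\|^2\to0$.

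Consequently $h(\sigma)$ concentrates around a deterministic value $h_N$. For fixed $k$, the messages $X^k$ are then within $o(1)$ in mean square of the messages $\tilde X^k$ computed from $\tilde\sigma$ with field $h_N\one$. Lemma~\ref{lem:local} applies to $\tilde X^k$. Moreover, $\E\tilde X^k_e$ takes the same value for all but $o(N)$ edges $e$. So part (i) of Lemma~\ref{lem:equilibrium} implies the assumption of part (ii), and \eqref{e:freeenergy} holds. Now
\[
0\leq\HH(\rho|\nu)=\log Z(\Omega)-\Sh(\rho)-\beta\sum_{ij\in E}\rho[\sigma_i\sigma_j],
\]
and $\log Z(\Omega)\leq N\phi(m)+o(N)$ by (G3). This proves the first and the last assertion.

Under (BP), include its conclusion in the definition of $\mathcal G_N$, by a diagonal argument. Let $\eta$ be any deterministic sequence of initial configurations. Then (BP) and part (i) imply the assumption of part (ii), and we conclude in the same way.
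\end{proof}

\section{The covariance estimate}\label{sec:cov}

In this section we prove Proposition~\ref{prop:cov}.

\subsection{Softening the constraint}

By \eqref{e:phiprime}, there is $\lambda>0$ such that
\[
\phi(m')+h_*(m'-m)-\tfrac\lambda2(m'-m)^2\leq\phi(m)-(m'-m)^2\qquad\text{for all }m'\in[-1,1].
\]
Define a probability measure on $\{\pm1\}^N$ by
\begin{equation}
\mu(\sigma)\propto\exp\Big[\beta\sum_{ij\in E}\sigma_i\sigma_j+Nh_*(\bar\sigma-m)-\frac{\lambda N}2(\bar\sigma-m)^2\Big].
\end{equation}
Then $\nu_{t,y}=\mu_{t,y}(\cdot|\Omega)$. By (G3) and the last assertion of Proposition~\ref{prop:entropy},
\begin{equation}\label{e:soft}
\mu(\Omega)\geq e^{-o(N)},\qquad\mu\big[e^{N(\bar\sigma-m)^2}\big]\leq e^{o(N)},\qquad\mu\big(|\bar\psi-\mu_\T[\psi]|>\epsilon\big)\leq e^{-c(\psi,\epsilon)N}
\end{equation}
for every local statistic $\psi$ and every $\epsilon>0$. In the rest of this section, $\sigma\sim\mu$ in \eqref{e:obs}. By the first bound in \eqref{e:soft}, it suffices to prove Proposition~\ref{prop:cov} for this law of $y_t$.

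\subsection{A macroscopic bound}

\begin{lemma}\label{lem:macro}
There are $K\geq1$ and $\cF_t$-measurable $\Xi_t\geq0$, with $\sup_t\E[e^{\Xi_t}]\leq e^{o(N)}$, such that for all $t\in[0,1]$ and $h\in\R^N$,
\begin{equation}\label{e:macro}
\big|\mu_{t,y_t+h}[\sigma]-\mu_{t,y_t}[\sigma]\big|^2+|\cov(\mu_{t,y_t+h})|_\op\leq K(|h|^2+\Xi_t).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: approximate solutions from samples.} Fix $(t,y)$ and let $\sigma\sim\mu_{t,y}$. All error terms in this step are uniform in $(t,y)$. Define $z^k$ by \eqref{e:Xk}, with
\[
b=\beta_t,\qquad g=y+(h_*-\lambda(\bar\sigma-m))\one .
\]
The conditional law of the spins in a set of bounded size, given all others, is within $O(1/N)$ of that in the Ising model with parameters $(b,g)$.

For $k\geq1$ let $M^k_{ij}=\tanh(g_i+\sum_{l\neq j}X^{k-1}_{li})$, so that $X^k=\artanh(M^k\tanh b)$. Let $\Lambda^k_{ij}$ be the set of vertices at distance less than $k$ from $i$ in $G\setminus j$. If the neighbourhood of $ij$ is a tree, then the conditional mean of $\sigma_i$ given the spins outside $\Lambda^k_{ij}$ is $\Theta_{ij}(M^k_{ij})+O_k(1/N)$, where
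\[
\Theta_{ij}(M)=\frac{M+\sigma_j\tanh b}{1+M\sigma_j\tanh b}.
\]
The map $\Theta_{ij}$ is bi-Lipschitz on $[-1,1]$, and these conditional means form a bounded backward martingale in $k$. Hence, for fixed $k_1\geq k_0\geq 1$,
\begin{equation}\label{e:step1a}
\sum_{k=k_0}^{k_1}\E[\res(z^k)^2]\leq C+o(1),
\end{equation}
with $C$ independent of $k_0$ and $k_1$.

We need the following orthogonality. Let $f_a$ be bounded functions, indexed by vertices or edges, that depend on the spins near $a$ and in a Lipschitz way on $\bar\sigma$. Let $\Delta_a$ be $f_a$ minus its conditional mean given the spins outside a bounded neighbourhood of $a$. Then $\E[\Delta_a\Delta_{a'}]=O(1/N)$ when $a$ and $a'$ are far apart. So the matrix $(\E[\Delta_a\Delta_{a'}])$ has bounded norm.

Take $f_i=\sigma_i$. For fixed $k$ and every projection $\Pi$ of rank at most $\epsilon_NN$, we get
\begin{equation}\label{e:step1b}
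\E\|\Pi(\sigma-\mm(z^k))\|^2=o(1).
\end{equation}
Next take $f_e=(\Theta_e(M_e^{k_0})-\Theta_e(M_e^\circ))^2$ for a deterministic $M^\circ\in[-1,1]^{\vec E}$, and condition on the spins outside $\Lambda_e^k$. For $k\geq k_0$, Jensen's inequality gives
\begin{equation}\label{e:step1c}
\|M^k-M^\circ\|\leq C\|M^{k_0}-M^\circ\|+o(1)\qquad\text{with probability }1-o(1),
\end{equation}
with $C$ independent of $k$ and $k_0$. Let $k_1$ tend to infinity slowly with $N$. Then for every $(t,y)$ there is $k\geq k_0$ such that $\E[\res(z^k)^2]=o(1)$ and \eqref{e:step1b}--\eqref{e:step1c} hold, uniformly in $\Pi$ and $M^\circ$.

\emph{Step 2: a reference triple known in advance.} Fix $\delta$ small compared with $\delta_0$. We choose $k_0$ large and then $\tau\in(0,\delta)$ small. Let $s=\max\{0,(\lfloor t/\tau\rfloor-1)\tau\}$. Then $t-s<2\tau$, and either $s=0$ or $t-s\geq\tau$.

Let $\tilde M$ be $M^{k_0}$ computed from $\sigma$ with coupling $\beta_s$ and field $y_s+h_*\one$. Consider the same construction on $\T$, with $\sigma\sim\mu_\T$. Given the observations up to time $s$ in a large finite subtree around $e=ij$, the spins in this subtree form an Ising model with couplings of modulus at most $|\beta|$. Deleting the coupling on $e$ changes this law by a bounded factor. After the deletion, $\tilde M_e$ is the conditional mean of $\sigma_i$ given the spins at distance $k_0$. So by \eqref{e:nonrec} there is a function $M_e^\circ\in[-1,1]$ of these observations with
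\[
\E[(\tilde M_e-M_e^\circ)^2]\leq C\kappa^{2k_0}.
\]
For $s=0$ it is a constant. Define $M^\circ$ on $G$ by the same local rule, using that constant where the neighbourhood is not a tree.

Given $\sigma$, the quantity $\|\tilde M-M^\circ\|^2$ is an average of bounded variables with bounded range of dependence. Its conditional mean is a local statistic of $\sigma$, up to $o(1)$. By Hoeffding's inequality and \eqref{e:soft}, it is at most $C\kappa^{2k_0}$ except with exponentially small probability. There are finitely many values of $s$, so this is uniform in $t$.

Except with exponentially small probability, we also have $\|y_t-y_s\|\leq C\sqrt\tau$ and $|\bar\sigma-m|\leq\tau$. Moreover, $M^{k_0}$ is Lipschitz in $(b,g)$, with a constant depending on $k_0$. Hence there are $c>0$ and an event $\mathcal A_t\in\cF_t$ of probability at least $1-e^{-cN}$, on which $\|y_t-y_s\|\leq\delta$ and
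\begin{equation}\label{e:step2}
\mu_{t,y_t}\big(\|M^{k_0}-M^\circ\|+|\bar\sigma-m|>\delta\big)\leq e^{-cN}.
\end{equation}

Define the $\cF_s$-measurable triple
\[
z^\circ=\big(\beta_s,\ y_s+h_*\one,\ \artanh(M^\circ\tanh\beta_s)\big).
\]
If $\|h\|\leq r$, then $\mu_{t,y_t+h}\leq e^{2rN}\mu_{t,y_t}$, and adding $h$ to the field changes $M^{k_0}$ by at most $C_{k_0}r$. Take $r$ small. By \eqref{e:step1c} and \eqref{e:step2}, on $\mathcal A_t$ the triple of Step~1 for $(t,y_t+h)$ is within distance $\delta_0$ of $z^\circ$, with $\mu_{t,y_t+h}$-probability $1-o(1)$.

\emph{Step 3: the exceptional directions are observed.} Let $\Pi$ be the projection of Lemma~\ref{lem:rigid} for $z^\circ$. If $s>0$, set $\hat\sigma_i=(Y_t-Y_s)_i/(t-s)$ for $i\in[N]$. The coordinates of $\hat\sigma-\sigma$ are independent centred Gaussians of variance at most $1/\tau$, and they are independent of $\Pi$. If $s=0$, then $\Pi=P_0$, and we set $\hat\sigma=m\one$. Define
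\[
\Xi_t'=\log\mu_{t,y_t}\Big[\exp\big(\tfrac\tau4|\Pi(\sigma-\hat\sigma)|^2\big)\Big].
\]
Then $\E[e^{\Xi_t'}]\leq e^{o(N)}$. For $s>0$ this holds because $\Pi$ has rank $o(N)$, and for $s=0$ by \eqref{e:soft}.

Let $\Delta=\mu_{t,y_t+h}[\sigma]-\mu_{t,y_t}[\sigma]$. By Jensen's inequality, $\HH(\mu_{t,y_t+h}|\mu_{t,y_t})\leq(h,\Delta)$. So the entropy inequality gives
\begin{equation}\label{e:step3}
\mu_{t,y_t+h}\big[|\Pi(\sigma-\hat\sigma)|^2\big]\leq\frac4\tau\big(|h||\Delta|+\Xi_t'\big).
\end{equation}

\emph{Step 4: conclusion.} Fix observations in $\mathcal A_t$ and let $\|h\|\leq r$. Sample $\sigma\sim\mu_{t,y_t+h}$ and $\sigma'\sim\mu_{t,y_t}$ independently, and let $z,z'$ be their triples from Step~1. Since $\Pi\one=\one$, the fields of these triples satisfy $|g-g'|\leq|h|+\lambda|\Pi(\sigma-\sigma')|$. By \eqref{e:rigid}, \eqref{e:step1b} and \eqref{e:step3},
\[
\E|\mm(z)-\mm(z')|^2\leq C\big(|h|^2+|h||\Delta|+\Xi_t'\big)+o(N).
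\]
By \eqref{e:step1b} for projections of rank one, the same bound holds for $\E(v,\sigma-\sigma')^2$, for every unit vector $v$. This last quantity is at least $(v,\Delta)^2+\var(v,\sigma)$. Absorbing the term $|h||\Delta|$ gives \eqref{e:macro} with $\Xi_t=\Xi_t'+o(N)$.

The left-hand side of \eqref{e:macro} never exceeds $5N$. After increasing $K$, the bound therefore also holds for $\|h\|>r$, and outside $\mathcal A_t$ if we set $\Xi_t=cN$ there.
\end{proof}

Define the deterministic quantity
\begin{equation}\label{e:xi}
\xi(t,y)=|\cov(\mu_{t,y})|_\op+\sup_h\Big(\big|\mu_{t,y+h}[\sigma]-\mu_{t,y}[\sigma]\big|^2-4K|h|^2\Big).
\end{equation}
Both terms are nonnegative. By \eqref{e:macro} and the triangle inequality,
\begin{equation}\label{e:xibound}
\xi(t,y_t+h)\leq7K(|h|^2+\Xi_t)\qquad\text{for all }h\in\R^N.
\end{equation}

\subsection{From macroscopic to microscopic bounds}

Let $\sigma^i$ be $\sigma$ with the spin at $i$ flipped. Set $\partial_iF(\sigma)=F(\sigma^i)-F(\sigma)$ and $[F]^2=\sum_i\|\partial_iF\|_\infty^2$. Let
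\[
\cE_{t,y}(F)=\sum_i\mu_{t,y}\big[\var(F\,|\,\sigma_j,\ j\neq i)\big]
\]
be the Dirichlet form of heat-bath Glauber dynamics for $\mu_{t,y}$. Note that $\cE_{t,y}(F)\leq[F]^2$ and $\var_{\mu_{t,y}}(F)\leq N[F]^2$. In the next lemma it is essential that $a_0$ does not depend on $\Gamma$.

\begin{lemma}\label{lem:micro}
There is $a_0<\infty$ such that for every $\Gamma\geq1$ there is $\epsilon>0$ with the following property, for large $N$ and all $(t,y)$. If $\xi(t,y)\leq\epsilon N$ and
\begin{equation}\label{e:wpi}
\var_{\mu_{t,y}}(F)\leq\Gamma\cE_{t,y}(F)+\epsilon[F]^2\qquad\text{for all }F,
\end{equation}
then $|\cov(\mu_{t,y})|_\op\leq a_0$.
\end{lemma}

\begin{proof}
A unit vector is the sum of a vector supported on at most $N/L^2$ sites and a vector with entries of modulus at most $L/\sqrt N$, each of norm at most $1$. We bound the variance of $F=(v,\sigma)$ for the two kinds of $v$ separately.

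\emph{Small support.} Let $\tilde F=\sum_iv_i\,\mu_{t,y}[\sigma_i|\sigma_{\Lambda_k(i)^c}]$ and $v^+=(|v_i|)_i$. Self-avoiding paths through a ball of radius $k$ have length at most $n_k=d^{k+2}$. Take $L$ large in terms of $k$. By \eqref{e:saw} and \eqref{e:small},
\begin{align*}
\cov(F,F-\tilde F)&=\sum_{i,j}v_iv_j\,\mu_{t,y}\big[\cov(\sigma_i,\sigma_j|\sigma_{\Lambda_k(i)^c})\big]\leq\sum_{n\leq n_k}\theta^n(v^+,A_nv^+)+o(1)\leq C,\\
[\tilde F]&\leq2\sum_{k<n\leq n_k}\theta^n|A_nv^+|+\frac{C_k}{\sqrt N}\sum_i|v_i|\leq Ck\kappa^k+\frac{C_k}L .
\end{align*}
Here $C$ does not depend on $k$, and the term with $C_k$ accounts for the interaction through $\bar\sigma$. Choose $k$ and then $L$ such that $(\Gamma+1)[\tilde F]^2\leq1$. Then $\var(\tilde F)\leq1$ by \eqref{e:wpi}. Hence $\var(F)\leq C+\sqrt{\var(F)}$, which bounds $\var(F)$ independently of $\Gamma$.

\emph{Small entries.} We show that a large variance would produce a large macroscopic response. Let $\mu^s=\mu_{t,y+sv}$, and let $P_u^s$ be the heat-bath semigroup of $\mu^s$. Its generator is $\mathcal L=\sum_ic_i\partial_i$.

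We first record bounds on the derivatives of $P^s_uF$. Treat $s$ as an additional coordinate, with $\partial_0=(\sqrt N/L)\,\partial/\partial s$. The interaction matrix of $\mu^s$ has bounded absolute row sums. So the rates satisfy
\[
\sum_{j\geq0}\|\partial_jc_i\|_\infty+\sum_{j,l\geq0}\|\partial_j\partial_lc_i\|_\infty\leq C,\qquad\sum_{i}\|\partial_jc_i\|_\infty\leq C\quad(j\geq1).
\]
Moreover, $\partial_j\mathcal Lf=\mathcal L\partial_jf+\sum_i(\partial_jc_i)(\partial_if)(\sigma^j)$, with the convention $\sigma^0=\sigma$. Differentiate the backward equation once and twice. The maximum principle and Gronwall's inequality then give
\begin{equation}\label{e:speed}
[P_u^0F]\leq2e^{Cu},\qquad\sum_{j,l\geq0}\|\partial_j\partial_lP_u^sF\|_\infty\leq Ce^{Cu}\sum_i|v_i|\leq Ce^{Cu}\sqrt N .
\end{equation}

Since $\frac d{du}\var(P_u^0F)=-2\cE_{t,y}(P_u^0F)$, the bounds \eqref{e:wpi} and \eqref{e:speed} give $\var(P_\Gamma^0F)\leq\frac12\var(F)+1$ for small $\epsilon$. Let $\rho^s=\mu^0P_{2\Gamma}^s$ and $\psi(s)=\rho^s[F]-\mu^0[F]$. Differentiating the identity $\mu^s[P_{2\Gamma}^sF]=\mu^s[F]$ at $s=0$ shows that
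\[
\psi'(0)=\var(F)-\var(P_\Gamma^0F)\geq\tfrac12\var(F)-1 .
\]
By \eqref{e:speed}, $|\psi''|\leq C_\Gamma L^2/\sqrt N$. Take $s=\delta\sqrt N$, with $\delta$ small in terms of $\Gamma$ and $L$. Then
\begin{equation}\label{e:response}
\psi(s)\geq s\big(\tfrac12\var(F)-2\big).
\end{equation}

On the other hand, the inequality $\HH(\rho^s|\mu^s)\leq\HH(\mu^0|\mu^s)$ is equivalent to $\HH(\rho^s|\mu^0)\leq s\psi(s)$. By the entropy inequality and \eqref{e:xi},
\[
2s\psi(s)\leq\HH(\rho^s|\mu^0)+\int_0^{2s}\big(\mu^u[F]-\mu^0[F]\big)\,du\leq s\psi(s)+2s\big(4\sqrt Ks+\sqrt{\epsilon N}\big).
\]
If $\epsilon\leq\delta^2$, then $\psi(s)\leq(8\sqrt K+2)s$. With \eqref{e:response}, this gives $\var(F)\leq16\sqrt K+8$.
\end{proof}

\subsection{Propagation along the flow}

\begin{lemma}\label{lem:terminal}
There is $\Gamma_1\geq 1$ such that $\var_{\mu_{1,y}}(F)\leq\Gamma_1\cE_{1,y}(F)$ for all $y$ and $F$.
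\end{lemma}

\begin{proof}
After fixing any set of spins, $\mu_{1,y}$ has the form $\exp[(g,\sigma)-\frac\lambda{2N}\Sigma^2]$, where $\Sigma$ is the sum of the $n$ free spins. Fixing one more spin $\sigma_i$ shifts the field on the others by $-\lambda\sigma_i/N$. The derivative of a mean with respect to a constant field is its covariance with the sum of the spins.

We use this three times. First, $\cov(\sigma_i,\Sigma-\sigma_i)\leq0$, so $\var(\Sigma)\leq N$ for all these measures. Next, $|\cov(\sigma_i,\Sigma)|\leq1+\lambda$. Finally, the influences $\frac12(\E[\sigma_j|\sigma_i=1]-\E[\sigma_j|\sigma_i=-1])$, for $j\neq i$, have modulus at most $C/N$.

By \cite{ALO}, if the matrix of influences has eigenvalues at most $\eta_n$ whenever $n$ spins are free, then the spectral gap is at least $\prod_{n=2}^N(1-\eta_n/(n-1))$. Here $\eta_n\leq C(n-1)/N$, so the product is bounded below.
\end{proof}

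By the \emph{process started at $(t,y)$} we mean $y_s=y+\mathsf K^T((s-t)\mathsf K\sigma+B_{s-t})$ for $s\in[t,1]$, with $\sigma\sim\mu_{t,y}$. The conditional law of $\sigma$ at time $s$ is again $\mu_{s,y_s}$. Let $c_1=1/(7K)$.

\begin{lemma}\label{lem:bootstrap}
There is $\alpha_0>0$ such that the following holds for large $N$. Suppose that $\xi(t,y)\leq\alpha_0N$ and that the process started at $(t,y)$ satisfies
\begin{equation}\label{e:boot-ass}
\int_t^1\E\big[e^{c_1\xi(s,y_s)}\big]\,ds\leq e^{\alpha_0N}.
\end{equation}
Then $|\cov(\mu_{t,y})|_\op\leq a_0$.
\end{lemma}

\begin{proof}
Let $\Gamma=\Gamma_1\exp(a_0|\mathsf K|_\op^2)$, and take $\epsilon$ from Lemma~\ref{lem:micro}. Write $\var_s$, $\cE_s$, $\xi_s$ and $a_s$ for the variance, the Dirichlet form, the quantity \eqref{e:xi} and the norm of the covariance matrix at $(s,y_s)$. The defect in the Poincar\'e inequality is
\[
\mathsf d_s=\sup_{[F]\leq1}\big(\var_s(F)-\Gamma\cE_s(F)\big)\in[0,N].
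\]
For $[F]\leq1$ and $0<\ell\leq\epsilon N$, we claim that
\begin{equation}\label{e:three}
a_s\var_s(F)\leq a_0\var_s(F)+C\ell\,\mathsf d_s+N^21_{\xi_s>\ell}.
\end{equation}
If $\xi_s>\ell$, the last term suffices. If $\xi_s\leq\ell$ and $\mathsf d_s\leq\epsilon$, then $a_s\leq a_0$ by Lemma~\ref{lem:micro}. If $\xi_s\leq\ell$ and $\mathsf d_s>\epsilon$, then $a_s\leq\ell$ and $\var_s(F)\leq\Gamma+\mathsf d_s\leq C\mathsf d_s$.

Let $\E_s$ denote conditional expectation at time $s$. By It\^o's formula, for $u\geq s$,
\[
-\frac d{du}\E_s[\var_u(F)]=\E_s\big[|\mathsf K\cov_u(F,\sigma)|^2\big]\leq|\mathsf K|_\op^2\,\E_s[a_u\var_u(F)].
\]
Additional conditioning reduces variances on average, so $\E_s[\cE_1(F)]\leq\cE_s(F)$. By \eqref{e:three}, Gronwall's inequality and Lemma~\ref{lem:terminal},
\[
\var_s(F)\leq\Gamma\cE_s(F)+C\int_s^1\E_s\big[\ell\,\mathsf d_u+N^21_{\xi_u>\ell}\big]\,du .
\]
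Take the supremum over $F$ and then the expectation. With \eqref{e:boot-ass}, the function $x(s)=\E[\mathsf d_s]$ satisfies
\begin{equation}\label{e:osgood}
x(s)\leq C_2\ell\int_s^1x(u)\,du+C_2N^2e^{\alpha_0N-c_1\ell}\qquad\text{for all }0<\ell\leq\epsilon N .
\end{equation}

Suppose that $x\leq e^{-\alpha N}$ on $[s_1,1]$, where $8\alpha_0\leq\alpha\leq c_1\epsilon$. Take $\ell=\alpha N/c_1$ in \eqref{e:osgood}. For $s\geq s_1-c_1/(2C_2)$, Gronwall's inequality gives
\[
x(s)\leq CN^2e^{(\alpha_0-\alpha)N}e^{\alpha N/2}\leq e^{-\alpha N/4}.
\]
We can start with $s_1=1$ and $\alpha=c_1\epsilon$, since $x(1)=0$. If $\alpha_0$ is small enough, we reach time $t$ in a bounded number of steps. So $\mathsf d_t\leq\epsilon$, and Lemma~\ref{lem:micro} completes the proof.
\end{proof}

\subsection{Restoring the constraint}

\begin{proof}[Proof of Proposition~\ref{prop:cov}]
Fix small constants $r_1\gg r>0$. By Lemma~\ref{lem:macro}, \eqref{e:soft} and Markov's inequality, with probability at least $1-e^{-cN}$,
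\begin{equation}\label{e:goodevent}
\Xi_t\leq r_1N,\qquad\int_t^1\E[e^{\Xi_s}|\cF_t]\,ds\leq e^{r_1N},\qquad\|y_t\|\leq C,\qquad|\mu_{t,y_t}[\bar\sigma]-m_N|\leq r .
\end{equation}
Fix such observations and let $\|h\|\leq r_1$. Tilt the conditional law given $\cF_t$ by $e^{(h,\sigma)}$. The density of this tilt is at most $e^{2r_1N}$, and under it $(y_s+h)_{s\geq t}$ is the process started at $(t,y_t+h)$. By \eqref{e:xibound} and \eqref{e:goodevent}, Lemma~\ref{lem:bootstrap} applies if $r_1$ is small. Thus
\begin{equation}\label{e:softcov}
\sup_{\|h\|\leq r_1}|\cov(\mu_{t,y_t+h})|_\op\leq a_0 .
\end{equation}

It remains to condition on $\Sigma=\sum_i\sigma_i$. Let $y=y_t+h$ with $\|h\|\leq r_1$. Since $\|y\|\leq C$, there are two disjoint independent sets $U,U'$ of $G$, each of size at least $cN$, on which $|y_i|\leq C$.

Given $\sigma_{U^c}$, and for any $\zeta\in[-N,N]$, the law of $\sigma_U$ is a product measure reweighted by $e^{-\lambda(\Sigma-\zeta)^2/2N}$. The fields of the product measure are bounded and depend continuously on $\zeta$. By the intermediate value theorem, we can choose $\zeta=\zeta(\sigma_{U^c})$ equal to the mean of $\Sigma$ under this product measure. The weight then has mean at least $e^{-\lambda/2}$. The local limit theorem for independent, uniformly nondegenerate spins gives, for $x$ of the right parity and fixed $L$,
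\begin{equation}\label{e:llt}
\frac{c_L}{\sqrt N}\,1_{|x-\zeta|\leq L\sqrt N}\leq\mu_{t,y}(\Sigma=x|\sigma_{U^c})\leq\frac C{\sqrt N},\qquad\mu_{t,y}[(\Sigma-\zeta)^2]\leq CN .
\end{equation}
In particular $\var(\Sigma)\geq cN$. So adding a constant field moves the mean of $\bar\sigma$ at a rate bounded below.

Now let $\|h\|\leq r$. By \eqref{e:goodevent} and \eqref{e:softcov}, $|\mu_{t,y_t+h}[\bar\sigma]-m_N|\leq Cr$. Adding a constant field of size at most $C'r$, we obtain a field $y$ with $\|y-y_t\|\leq r_1$ and $\mu_{t,y}[\Sigma]=Nm_N$. This does not change the canonical measure. Since $\var(\Sigma)\leq a_0N$, we have $|\zeta-Nm_N|\leq C\sqrt N$ with probability at least $1/2$. So \eqref{e:llt} gives $\mu_{t,y}(\Omega)\geq c/\sqrt N$.

By the upper bound in \eqref{e:llt}, the law of $\sigma_{U^c}$ under $\nu_{t,y}$ therefore has bounded density with respect to its law under $\mu_{t,y}$. Hence $\var_{\nu_{t,y}}(v,\sigma)\leq Ca_0|v|^2$ whenever $v$ vanishes on $U$. The same holds with $U'$ in place of $U$. Writing $v=v1_{U^c}+v1_U$ proves \eqref{e:tube}.
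\end{proof}

\section{Belief propagation at large degree}\label{sec:larged}

In this section we prove Proposition~\ref{prop:larged}. Constants $c,C$ now depend only on $\gamma_0$. An error $o_d(1)$ tends to $0$ as $d\to\infty$, with $N$ large in terms of $d$. Set
\[
\gamma=\theta\sqrt d\leq\gamma_0,\qquad W=\operatorname{sign}(\beta)(A-dP_0)/\sqrt d,\qquad\langle x,x'\rangle=(x,x')/N .
\]
We may assume $\beta\neq0$. By (G1), $|W|_\op\leq2$.

For large $d$, belief propagation reduces to the TAP equations of the SK model. Their solutions were counted with the Kac--Rice formula in \cite{BM,FMM}, and their uniqueness in the whole high temperature phase is part of \cite{OAI}. The computation below is a sparse version of these Gaussian arguments. In place of the Kac--Rice formula, we bound the volume of a set of approximate solutions from above and from below.

\begin{lemma}\label{lem:ball}
Fix $q_0,L,\epsilon>0$. Let $u,v,s\in\R^N$ satisfy $|u_i|,|v_i|\leq L$, $\bar v=0$ and $q=\|v\|^2\geq q_0$. Over the random graph,
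\[
\frac1N\log\P(\|Wv-s\|\leq\epsilon)\leq\frac12\log\frac{e\epsilon^2}q-\langle u,s\rangle+\frac12\big(q\|u\|^2+\langle u,v\rangle^2\big)+L\epsilon+o_d(1).
\]
\end{lemma}

\begin{proof}
Replacing $v$ by $-v$ if necessary, assume $\beta>0$. We may also assume $\|s\|\leq L\sqrt d+\epsilon$, since otherwise the event is empty. Round $u$ and $v$ to multiples of $1/d$ and recentre $v$. This changes $Wv$ and the right-hand side by $o_d(1)$. The labels $(u_i,v_i)$ now take a number of values that is bounded in $N$.

Work in the configuration model. Let $p_1$ and $p$ be the empirical laws of the labels on vertices and on directed edges. Then $\langle u,Wv\rangle=\frac d2p[k]$, where $k=(uv'+vu')/\sqrt d$. On the event in question, $\frac d2p[k]\geq\langle u,s\rangle-L\epsilon$.

Write $\HH=\HH(p|p_1\otimes p_1)$. Since $\bar v=0$, the entropy inequality gives, for $a\in\{1,2\}$,
\[
\frac d2\big(a\,p[k]-\HH\big)\leq\frac d2\log(p_1\otimes p_1)[e^{ak}]=\frac{a^2}2\big(q\|u\|^2+\langle u,v\rangle^2\big)+o_d(1).
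\]
Take $a=2$ and use \eqref{e:type}. The edge laws with $\HH\geq d^{-1/2}$ then contribute at most $-\langle u,s\rangle+C_{L,\epsilon}-\sqrt d/4$ to the exponent, and can be ignored. For the others, $a=1$ bounds the exponent of their probability by all terms in the claim except the first.

It remains to bound the probability of the event given $p$, when $\HH<d^{-1/2}$. Given $p$, the labels seen by the half-edges are arranged uniformly within each class of vertices. At the cost of a factor $N^{O(1)}$, we may take them to be independent, with the conditional laws given by $p$.

By Pinsker's inequality, for all but a fraction $o_d(1)$ of the vertices $i$, the conditional variance of $v'$ is $q+o_d(1)$. For such $i$, the Berry--Esseen theorem gives
\[
\E\big[e^{-((Wv)_i-s_i)^2/2\epsilon^2}\big]\leq\epsilon/\sqrt q+o_d(1).
\]
For the other vertices we bound this expectation by $1$. The indicator of the event is at most $e^{N/2}\prod_ie^{-((Wv)_i-s_i)^2/2\epsilon^2}$, which gives the first term of the claim.
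\end{proof}

\begin{lemma}\label{lem:det}
Assume (G1) and (G2), and fix $\eta\in(0,1)$. Let $\mathsf D$ be a diagonal matrix with entries in $[0,\gamma_0]$ of mean $b$, and let $J=1+b\mathsf D-W\mathsf D$. Then
\[
\frac1{2N}\log\det(J^TJ+\eta)\leq\frac{b^2}2+C\sqrt\eta+o_d(1).
\]
\end{lemma}

\begin{proof}
Write $\|M\|_2^2=\frac1N\tr M^TM$. For $u\in[0,1]$ let $J_u=1+u^2b\mathsf D-uW\mathsf D$. Define
\[
U_n(i,j)=\big(\operatorname{sign}(\beta)/\sqrt d\big)^n\sum\mathsf D_{i_1}\cdots\mathsf D_{i_n},
\]
where the sum is over non-backtracking walks $i=i_0,\dots,i_n=j$. By (G2), all but $o(N)$ rows of $U_n$ have norm at most $\gamma_0^n$. By (G1), the vector $(\frac1d\sum_{l\sim i}\mathsf D_l-b)_i$ is $O(d^{-1/2})$ in the norm $\|\cdot\|$. Separating the walks that backtrack at the start, we get
\[
W\mathsf DU_n=U_{n+1}+b\mathsf DU_{n-1}+o_d(1)\qquad\text{in }\|\cdot\|_2,
\]
with $U_{-1}=0$. The rank one part of $W$ does not contribute as $N\to\infty$.

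Let $M=\sum_{n\leq n_0}u^nU_n$, where $\gamma_0^{n_0}\leq\eta$. For large $d$ it follows that $\|M\|_2\leq C$ and $\|J_uM-1\|_2\leq C\eta$. Since $|(J_u^TJ_u+\eta)^{-1}J_u^T|_\op\leq\eta^{-1/2}$, we obtain
\begin{align*}
&\|\eta(J_u^TJ_u+\eta)^{-1}\|_2=\|\eta(J_uJ_u^T+\eta)^{-1}\|_2\leq\|\eta(J_uJ_u^T+\eta)^{-1}J_uM\|_2+C\eta\leq C\sqrt\eta,\\
&(J_u^TJ_u+\eta)^{-1}J_u^T=M-\eta(J_u^TJ_u+\eta)^{-1}M+O(\sqrt\eta)\qquad\text{in }\|\cdot\|_2 .
\end{align*}
The derivative $\partial_uJ_u=2ub\mathsf D-W\mathsf D$ has bounded norm. Therefore
\[
\frac d{du}\,\frac1{2N}\log\det(J_u^TJ_u+\eta)=\frac1N\tr\big[M(2ub\mathsf D-W\mathsf D)\big]+O(\sqrt\eta)=ub^2+O(\sqrt\eta)+o_d(1).
\]
In the last step, by (G2), only $\frac1N\tr\mathsf D=b$ and $\frac1N\tr(U_1W\mathsf D)=b^2+o_d(1)$ contribute. Integrating over $u$ gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:larged}]
Consider a sequence of triples $(\beta,h\one,X)$, with $h$ bounded in $N$, whose residuals and mean magnetisations $\overline\mm$ tend to $0$. We show that $q=\|\mm\|^2\to0$, provided the graphs lie in certain sets of probability tending to $1$. By the first estimate below, this implies $\|X\|\to0$, and hence (BP).

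\emph{Reduction to the TAP equations.} Let $H_i=h+\sum_lX_{li}$ and $\vartheta=\tanh\beta$. Up to errors that are $o(1)$ in the norm $\|\cdot\|$, we have $X_{ji}=f_\beta(H_j-X_{ij})$. This gives $|X_{ji}|\leq C\theta(|\mm_j|+\theta|\mm_i|)$, and then
\[
X_{ji}=\vartheta\mm_j-\vartheta^2(1-\mm_j^2)\mm_i+O\big(\theta^3(|\mm_i|+|\mm_j|)\big).
\]
Sum over $j\sim i$, and apply (G1) to the vector $(\mm_j^2-q)_j$. We obtain
\begin{equation}\label{e:tap}
\big\|H-h\one-\gamma W\mm+\gamma^2(1-q)\mm\big\|\leq Cd^{-1/2}\sqrt q+o(1).
\end{equation}
Take the inner product with $\mm$ and use $\langle H,\mm\rangle\geq q$. Along any subsequence on which $q$ stays away from $0$, this gives
\[
1\leq2\gamma-\gamma^2(1-q)+Cd^{-1/2}.
\]
For large $d$ we thus have $\gamma\geq1/3$ and $q\geq(1-\gamma_0)^2/2$. It remains to exclude this case.

Put $x=(H-h\one)/\gamma$ and $\varphi(x)=\tanh(h+\gamma x)$, applied coordinatewise. Then $\mm=\varphi(x)$ and $0\leq\varphi'\leq\gamma_0$. By \eqref{e:tap}, $\|x\|\leq4$. Since $\overline\mm\to0$, it follows that $|h|\leq C$ and
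\[
b:=\overline{\varphi'(x)}=\gamma(1-q)\geq c .
\]
The map $\Phi(x')=x'+b\varphi(x')-W\varphi(x')$ satisfies $\|\Phi(x)\|\leq Cd^{-1/2}$. Define
\[
\zeta=\frac{\langle\mm,W\mm\rangle}{2q}\leq1,\qquad a=\zeta-b .
\]
Up to $O(d^{-1/2})$, we have $\langle x-a\mm,\mm\rangle=\zeta q$ and $2a=\langle x,\mm\rangle/q-b\geq1/\gamma-\gamma$. Hence
\begin{equation}\label{e:arange}
\tfrac12(1-\gamma_0)\leq a\leq1-b .
\end{equation}

Round $(h,q,b,a)$ down to multiples of $1/N$. This causes negligible errors and leaves polynomially many possible values. For fixed values, let $\zeta=a+b$. Let $\mathcal Y$ be the set of $x'\in\R^N$ with $\|x'\|\leq5$ for which each of
\[
\overline{\varphi(x')},\qquad\|\varphi(x')\|^2-q,\qquad\overline{\varphi'(x')}-b,\qquad\langle x'-a\varphi(x'),\varphi(x')\rangle-\zeta q
\]
has modulus at most $\iota$. This set does not depend on the graph. Let $\mathcal V$ be the Lebesgue measure of $\{x'\in\mathcal Y:\|\Phi(x')\|\leq\epsilon\}$, divided by $(2\pi e\epsilon^2)^{N/2}$.

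We choose $R$ large, then $\iota$, $\eta$ and $\epsilon$ small in this order, and then $d$ large. We write $o_*(1)$ for errors that can be made arbitrarily small in this way.

\emph{A solution forces a large volume.} Let $J$ be the derivative of $\Phi$ at $x$. Let $\mathsf z$ be a centred Gaussian vector with covariance $(1-\eta)^2\epsilon^2(J^TJ+\eta)^{-1}$. With probability at least $1/2$,
\[
\|J\mathsf z\|^2+\eta\|\mathsf z\|^2=(1-\eta)^2\epsilon^2+o(1),\qquad\frac1N\sum_i\mathsf z_i^4\leq C\epsilon^4/\eta^2 .
\]
On this event $x+\mathsf z\in\mathcal Y$, and Taylor's formula gives
\[
\|\Phi(x+\mathsf z)\|\leq Cd^{-1/2}+(1-\eta)\epsilon+C\epsilon^2/\eta+o(1)\leq\epsilon .
\]
On the same event, the density of $\mathsf z$ equals $(2\pi e(1-\eta)^2\epsilon^2)^{-N/2}\det(J^TJ+\eta)^{1/2}e^{o(N)}$. So Lemma~\ref{lem:det} gives
\begin{equation}\label{e:vol-lower}
\frac1N\log\mathcal V\geq-\frac{b^2}2-o_*(1).
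\end{equation}

\emph{The expected volume is small.} For $x'\in\mathcal Y$ let $g=x'-a\varphi(x')$. Let $\chi$ be the truncation of the identity to $[-R,R]$, and let $\ell(g)=g\chi(g)-\frac12\chi(g)^2$. Apply Lemma~\ref{lem:ball} with
\[
v=\varphi(x')-\overline{\varphi(x')}\one,\qquad s=g+\zeta\varphi(x'),\qquad u=\chi(g)/q .
\]
Then $\Phi(x')=s-Wv$, $\|u\|\leq C$ and $\langle u,v\rangle=\zeta+O(\iota+1/R)$. Hence
\[
\frac1N\log\P(\|\Phi(x')\|\leq\epsilon)\leq\frac12\log\frac{e\epsilon^2}q-\frac{\overline{\ell(g)}}q-\frac{\zeta^2}2+o_*(1).
\]
Integrate over $\mathcal Y$ by changing variables from $x'$ to $g$. By Bernoulli's inequality, the Jacobian satisfies
\[
\prod_i(1-a\varphi'(x_i'))\geq(1-a)^{\sum_i\varphi'(x_i')}\geq(1-a)^{(b+\iota)N}.
\]
Also $\int_\R e^{-\ell(g)/q}dg\to\sqrt{2\pi q}$ as $R\to\infty$. Therefore
\begin{equation}\label{e:vol-upper}
\frac1N\log\E[\mathcal V]\leq-\frac{(a+b)^2}2-b\log(1-a)+o_*(1).
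\end{equation}

\emph{Comparison.} By \eqref{e:arange}, the main term of \eqref{e:vol-upper} minus that of \eqref{e:vol-lower} is
\[
b\big(-\log(1-a)-a\big)-\frac{a^2}2\leq(1-a)\big(-\log(1-a)-a\big)-\frac{a^2}2=-\sum_{n\geq3}\frac{a^n}{n(n-1)}\leq-\frac{(1-\gamma_0)^3}{48}.
\]
By Markov's inequality and a union bound, with high probability \eqref{e:vol-lower} fails for all possible values of $(h,q,b,a)$. For such graphs there is no solution with $q\geq(1-\gamma_0)^2/2$.
\end{proof}

\appendix
\section{Proof of Theorem~\ref{thm:slow}}\label{app:slow}

Linear functions satisfy $D((v,\sigma))\leq C|v|^2$, so the bound on the spectral gap follows from that on the covariance. We show that small covariances force $\nu$ to look locally like the free Ising model on the tree. This is a cavity argument in the style of \cite{CP}. Beyond $\beta_r$, that local structure is incompatible with (G1).

Let $\vartheta=\tanh\beta$. Since $\kappa>1$, we can fix $k$ such that the right-hand side of \eqref{e:nb} for $n=k$ is at most $\frac12d(d-1)^{k-1}\theta^k$. Work in the configuration model. Let $\mathcal A$ be the event that $G$ is simple, satisfies \eqref{e:nb} for $n=k$, and has $|\cov(\nu)|_\op\leq N/\omega_N$. It suffices to show that $\P(\mathcal A)\to0$.

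By spin flip symmetry, $\nu[\sigma]=0$. So on $\mathcal A$, every function $\psi$ satisfies
\begin{equation}\label{e:decor}
\frac1N\sum_i\nu[\sigma_i\psi]^2\leq\nu[\psi^2]/\omega_N .
\end{equation}

Choose two vertices $o,o'$ and $L$ edges uniformly at random, with $L$ fixed. With high probability they are far apart and have tree-like neighbourhoods. Let $\Lambda=\Lambda_k(o)\cup\{o'\}$. Obtain $G'$ from $G$ by deleting the $L$ edges, and $G''$ by also deleting the $n$ edges that leave $\Lambda$. The canonical Ising measures $\nu'$ and $\nu''$ of these graphs have bounded densities with respect to $\nu$.

In $G''$ there are $2L+n$ unmatched half-edges outside $\Lambda$. Call an $n$-tuple of them \emph{good} if, under $\nu''$, its spins are uniform, independent, and independent of $\sigma_\Lambda$, up to an error in total variation that tends to $0$ slowly.

Deleting an edge $ij$ multiplies the measure by a constant times $1-\vartheta\sigma_i\sigma_j$, and
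\[
\sigma_i(1-\vartheta\sigma_i\sigma_j)=\sigma_i-\vartheta\sigma_j
\]
is linear. So by \eqref{e:decor}, if $ij$ is one of the $L$ edges, then $\sigma_i$ is asymptotically orthogonal under $\nu''$ to all functions of the spins in $\Lambda$ and on the other deleted edges. Thus on $\mathcal A$, up to an event of probability $o(1)$, every tuple taken from $n$ distinct edges among the $L$ is good. These tuples form a fraction at least $1-C_k/L$ of all tuples.

Whether a tuple is good depends only on $(G'',o,o')$. Given these, the tuple to which $\Lambda$ is attached in $G$ is uniformly distributed. Hence the probability that $\mathcal A$ holds and this tuple is not good is at most $C_k/L+o(1)$.

Suppose that it is good. Since $\nu'\propto\nu''\prod(1+\vartheta\sigma_i\sigma_j)$, with the product over the edges leaving $\Lambda$, the laws of $\sigma_\Lambda$ under $\nu'$ and $\nu''$ agree up to $o(1)$. Under $\nu''$, this law is that of the free Ising model on the forest $\Lambda$, multiplied by a density $\Psi(\sum_{i\in\Lambda}\sigma_i)$ that comes from the constraint. Under $\nu'$, the spin $\sigma_{o'}$ is asymptotically uniform and independent of the spins in $\Lambda_k(o)$, again by \eqref{e:decor}. Hence $\Psi(x+1)-\Psi(x-1)=o(1)$ for every value $x$ of the sum over $\Lambda_k(o)$, and so $\Psi=1+o(1)$. It follows that
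\begin{equation}\label{e:treecorr}
\nu'[\sigma_o(A_k\sigma)_o]=d(d-1)^{k-1}\vartheta^k+o(1).
\end{equation}

On the other hand, every $\sigma\in\Omega$ is orthogonal to $\one$. On $\mathcal A$, the average over $o$ of the left-hand side of \eqref{e:treecorr} therefore has modulus at most $\frac12d(d-1)^{k-1}\theta^k$. So \eqref{e:treecorr} fails for a fraction at least $c_k>0$ of the vertices $o$. We conclude that $c_k\P(\mathcal A)\leq C_k/L+o(1)$. As $L$ is arbitrary, $\P(\mathcal A)\to0$. \qed

\end{document}
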